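\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}{Corollary}
\newtheorem{mainproposition}{Proposition}
\newtheorem{mainlemma}{Lemma}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\renewcommand{\themaincorollary}{\Alph{maincorollary}}
\renewcommand{\themainproposition}{\Alph{mainproposition}}
\renewcommand{\themainlemma}{\Alph{mainlemma}}
\newtheorem{Lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{Def}[Lem]{Definition}
\newtheorem{Rem}[Lem]{Remark}
\newtheorem{Que}[Lem]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\GL}{GL}
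\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Minimal Homeomorphisms and Diffeomorphisms of Tori\\ with Exponential Growth on Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In \cite{DT} minimal subsystems with several different statistical behaviors are built by inserting rare transition blocks into long orbit segments. We use loosely analogous blocks in homotopy classes of maps of tori. We prove that a matrix in $\GL(n,\Z)$ is the linear part of a minimal homeomorphism of $\T^n$ if and only if $1$ is an eigenvalue and every irreducible factor of its characteristic polynomial has a root of modulus one. The homeomorphism can be taken strictly ergodic. After an identity block is added, every such matrix is also the linear part of a minimal $C^r$ diffeomorphism, for any finite $r$.

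In particular, the linear part of a minimal homeomorphism of $\T^n$ need not be quasi-unipotent when $n\ge5$. This settles a problem left open by dos Santos and Urz\'ua-Luz. For $n\geq 8$ there are counterexamples of every finite smoothness.
\end{abstract}

\tableofcontents

\section{Introduction}

A homeomorphism of a compact metric space is \emph{minimal} if all its orbits are dense, and \emph{strictly ergodic} if it is minimal and has only one invariant probability measure. Building on Grillenberger \cite{Gri}, Dong and Tian \cite{DT} showed that a transitive hyperbolic system has minimal subsystems of almost full entropy whose ergodic measures approximate any given finite family of invariant measures. Here we ask for the whole manifold to be minimal, and for the entropy to be forced by the homotopy class.

\subsection{Linear Parts of Minimal Homeomorphisms}

Write $\T=\R/\Z$. A homeomorphism $f$ of $\T^n$ is homotopic to a unique automorphism $L\in\GL(n,\Z)$, called its \emph{linear part}. This is the action of $f$ on $H_1(\T^n,\Z)$. The matrix $L$ is \emph{quasi-unipotent} if all its eigenvalues are roots of unity. Otherwise its spectral radius $\operatorname{sp}(L)$ exceeds one, and Manning's inequality $h_{top}(f)\geq\log\operatorname{sp}(L)$ \cite{Man} gives positive entropy to every map in the homotopy class.

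Herman asked whether minimality is compatible with positive entropy, see \cite[p.~141]{Kat}. Examples on manifolds were given by Herman \cite{Her} and Rees \cite{Rees}, and strictly ergodic homeomorphisms by B\'eguin, Crovisier and Le Roux \cite{BCL}. Recently Lin and Tian \cite{LT} realized prescribed entropy functions on isolated minimal Cantor sets of smooth diffeomorphisms. In these constructions the entropy does not come from homology.

The homological problem was studied by dos Santos and Urz\'ua-Luz \cite{SU}. They proved that for $n\le4$ every minimal homeomorphism of $\T^n$ has quasi-unipotent linear part, and that in these dimensions every quasi-unipotent matrix with eigenvalue $1$ occurs. They left the case $n>4$ open. We know of no earlier minimal homeomorphism of a torus whose linear part is not quasi-unipotent. Our first result solves the problem in all dimensions.

\begin{Def}
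A matrix $A\in\GL(d,\Z)$ \emph{has no hyperbolic factor} if every factor of its characteristic polynomial that is irreducible over $\Q$ has a root of modulus one. We denote by $m(A)$ the number of distinct irreducible factors that are not cyclotomic.
\end{Def}

\begin{maintheorem}\label{thmA}
For $L\in\GL(n,\Z)$ the following are equivalent.
\begin{description}
\item[(I)] $L$ is the linear part of a minimal homeomorphism of $\T^n$.
\item[(II)] The automorphism $L$ is a uniform limit of strictly ergodic homeomorphisms of $\T^n$.
\item[(III)] $1$ is an eigenvalue of $L$, and $L$ has no hyperbolic factor.
\end{description}
\end{maintheorem}

\begin{Rem}
The necessity of (III) follows from classical theorems of Lefschetz and Franks \cite{Fra}. The new statement is that there is no other obstruction.
\end{Rem}

\subsection{Linear Parts of Minimal Diffeomorphisms}

Zhang \cite{Zh} proved that a diffeomorphism with a global dominated splitting is never minimal. So if $L$ is not quasi-unipotent, no diffeomorphism $C^1$-close to $L$ is minimal, and item (II) has no differentiable version. Differentiable examples nevertheless exist far from the linear map. Let $I_k$ be the identity matrix of size $k$.

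\begin{maintheorem}\label{thmB}
Suppose $A\in\GL(d,\Z)$ has no hyperbolic factor. Then for all integers $r\ge1$ and $k\geq m(A)+3$ there is a minimal $C^r$ diffeomorphism of $\T^{d+k}$ with linear part $A\oplus I_k$.
\end{maintheorem}

Up to identity blocks, the two categories therefore have the same answer.

\begin{maincorollary}\label{corA}
Let $A\in\GL(d,\Z)$ and $1\le r<\infty$. Some $A\oplus I_k$ is the linear part of a minimal $C^r$ diffeomorphism if and only if $A$ has no hyperbolic factor.
\end{maincorollary}

\subsection{Examples}

A \emph{Salem number} is a real algebraic integer $\lambda>1$ of degree at least $4$ whose other conjugates are $\lambda^{-1}$ and numbers of modulus one. An example is the root $1.722\ldots$ of $x^4-x^3-x^2-x+1$.

\begin{maincorollary}\label{corB}
Let $\lambda$ be a Salem number of degree $d$ and let $1\le r<\infty$. Then $\lambda$ is the spectral radius of the linear part of
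\begin{description}
\item[(I)] a strictly ergodic homeomorphism of $\T^n$, for every $n\geq d+1$;
\item[(II)] a minimal $C^r$ diffeomorphism of $\T^n$, for every $n\ge d+4$.
\end{description}
In particular the bound $n\le4$ of \cite{SU} is sharp, and quasi-unipotence fails for minimal $C^r$ diffeomorphisms of $\T^8$.
\end{maincorollary}

In the proof of Theorem \ref{thmB} the size of the derivative grows with $r$, so it does not give a $C^\infty$ example.

\begin{Que}
Is there a minimal $C^\infty$ diffeomorphism of a torus whose linear part is not quasi-unipotent? Is there a $C^1$ example on $\T^5$?
\end{Que}

\subsection{Transition Blocks}

We take the notion of a transition block from \cite[Section 5]{DT}. There, at each stage of an induction one adds transition blocks, which make every orbit see all patterns of a given size. The blocks are so rare that finitely many different statistical behaviors survive and are available at the next stage. Furstenberg's minimal skew product \cite{Fur} is an earlier smooth system in which different behaviors coexist.

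In Theorem \ref{thmB} we keep three behaviors of an auxiliary circle coordinate: fast contraction, rest and fast expansion. In \cite{DT} transition blocks exist because of mixing. Here they must be made by a small perturbation, and we make them out of the three surviving behaviors. A long contraction, an exponentially small translation and a long expansion write into the auxiliary coordinate a number that depends on the future $A$-orbit. This number tells the orbit how far to slide in the central direction of $A$ to hit a given open set. Then everything is undone. For Theorem \ref{thmA} no auxiliary coordinate is needed, because a $C^0$-small perturbation may depend directly on a long piece of the future.

Several other ingredients are borrowed. Category arguments in the closure of a conjugacy class are due to Fathi and Herman \cite{FH} and Glasner and Weiss \cite{GW}, following Anosov and Katok \cite{AK}. Density of the central direction is a standard tool for non-hyperbolic automorphisms, see Lind \cite{Lind}. Amplifying a tiny translation by a dilation is a device of Berger, Gourmelon and Helfter \cite{BGH}. The shifted grids below come from dimension theory \cite{Ost}.

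\subsection{Organization of the paper}

Section \ref{sec2} contains facts on toral automorphisms and on Baire category. In Section \ref{sec3} we state two propositions on transition blocks and derive two density lemmas from them. The main results are proved in Section \ref{sec4}, and the two propositions in the appendix.

\section{Preliminaries}\label{sec2}

\subsection{Toral Automorphisms}

\begin{Lem}\label{dense}
Let $A\in\GL(d,\Z)$. Choose one root $\lambda_i$ of each irreducible factor of its characteristic polynomial, and let $E_i\subseteq\mathbb C^d$ be the generalized eigenspace of $\lambda_i$. Put $E=\re\sum_iE_i$. Then no nonzero integer linear form vanishes on $E$, and there is $e\in E$ such that $\{te:t\ge0\}$ is dense in $\T^d$.
\end{Lem}

\begin{proof}
An integer form that vanishes on $E$ vanishes on each $E_i$. By Galois conjugation it vanishes on all generalized eigenspaces, so it is zero. Since $E$ is not a countable union of proper subspaces, some $e\in E$ is annihilated by no nonzero integer form. Now apply Kronecker's theorem.
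\end{proof}

The next lemma is Franks' semiconjugacy in the form we need.

\begin{Lem}[\cite{Fra}]\label{franks}
Let $f$ be a homeomorphism of $\T^n$ with linear part $L$. Let $\pi:\T^n\to\T^k$ be a surjective homomorphism with $\pi L=B\pi$, where $B\in\GL(k,\Z)$ has no eigenvalue of modulus one. Then there is a continuous surjection $h:\T^n\to\T^k$ with $hf=Bh$.
\end{Lem}

\begin{proof}
Write $\pi f=B\pi+P$ with $P:\T^n\to\R^k$ continuous. Split $P=P^u+P^s$ along the unstable and stable spaces of $B$. Then
$$h=\pi+\sum_{t\ge0}B^{-t-1}P^u\circ f^t-\sum_{t\ge1}B^{t-1}P^s\circ f^{-t}$$
satisfies $hf=Bh$. It is homotopic to $\pi$, so it induces a nonzero map on $H^k$, and hence it is onto.
\end{proof}

\subsection{Residual Properties}

Let $Y$ be a closed manifold. We give $\mathrm{Homeo}(Y)$ the uniform topology and $\Diff^r(Y)$ the $C^r$ topology. Both are completely metrizable, and nearby maps are homotopic. For an open set $O\neq\emptyset$, a function $\varphi\in C(Y)$ and $\eps>0$ define
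\begin{align*}
\mathcal U(O)&=\Big\{f:\ \bigcup_{t\ge0}f^{-t}O=Y\Big\},\\
\mathcal V(\varphi,\eps)&=\Big\{f:\ \Big|\int\varphi\,d\mu-\int\varphi\,d\mu'\Big|<\eps\text{ for all $f$-invariant }\mu,\mu'\Big\}.
\end{align*}
Here and below, functions in $C(Y)$ are real and measures are probabilities. Both sets are open, by compactness of $Y$ and of its space of measures. Letting $O$ run through a countable base and $\varphi$ through a countable dense set, we get the following from Baire's theorem.

\begin{Lem}\label{baire}
Let $\mathcal C$ be a nonempty subset of $\mathrm{Homeo}(Y)$ or of $\Diff^r(Y)$. If $\mathcal C\cap\mathcal U(O)$ is dense in $\mathcal C$ for every $O$, then minimal maps are residual in $\overline{\mathcal C}$. If every $\mathcal C\cap\mathcal V(\varphi,\eps)$ is also dense in $\mathcal C$, then strictly ergodic maps are residual in $\overline{\mathcal C}$.
\end{Lem}

\section{Minimal-dense Properties}\label{sec3}

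\subsection{The Topological Case}

The first kind of transition block corrects a Birkhoff average for all initial points at once. It is constructed in the appendix.

\begin{mainproposition}\label{propA}
Suppose the characteristic polynomial of $A\in\GL(d,\Z)$ is irreducible and has a root of modulus one. Let $\mathcal F\subseteq C(\T^d)$ be compact and let $\eps>0$. Then there is $N\geq1$ with the following property. For any $\varphi_0,\dots,\varphi_{N-1}\in\mathcal F$ there are homeomorphisms $G_t^a$ of $\T^d$, $0\le t\le N$, depending continuously on $a\in[0,1]$, such that
\begin{description}
\item[(1)] $G_0^a=G_N^a=G_t^0=\id$;
\item[(2)] $\dist(A^{t+1}G^a_{t+1}x,\,A^{t+1}G^a_tx)\le\eps$ for all $a$, $x$ and $0\le t<N$;
\item[(3)] $\displaystyle\Big|\frac1N\sum_{t=0}^{N-1}\Big(\varphi_t(A^tG_t^1x)-\int_{\T^d}\varphi_t\Big)\Big|<\eps$ for all $x$.
\end{description}
\end{mainproposition}

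\begin{mainlemma}\label{lemA}
Let $A$ be as in Proposition \ref{propA}, let $g$ be a strictly ergodic homeomorphism of $\T^k$, $k\ge1$, and let $B$ be an integer $d\times k$ matrix. Then
$$F(y,x)=(gy,\,Ax+By)$$
is a uniform limit of strictly ergodic homeomorphisms of $\T^k\times\T^d$.
\end{mainlemma}

\begin{proof}
Let $\nu$ be the invariant measure of $g$. It has full support and no atoms. Fix a continuous function $\varphi$ on $\T^k\times\T^d$ and $\eps>0$, and put $\bar\varphi(y)=\int\varphi(y,x)\,dx$. We claim that there is a homeomorphism $H$ such that $HFH^{-1}$ is uniformly $\eps$-close to $F$ and
\begin{equation}\label{claim}
\Big|\int\varphi\circ H\,d\mu-\int\bar\varphi\,d\nu\Big|\le(1+2\|\varphi\|)\eps
\quad\text{for every $F$-invariant }\mu .
\end{equation}

Write $F^t(y,x)=(g^ty,A^tx+b_t(y))$. Take $N$ from Proposition \ref{propA} for the compact family $\{\varphi(y,\cdot+b):y\in\T^k,\,b\in\T^d\}$. For each $y$ the functions $\varphi_t=\varphi(g^ty,\cdot+b_t(y))$ give homeomorphisms $G_t^{y,a}$. With these homeomorphisms kept fixed, item (3) remains true for the functions defined by any $y'$ in some neighborhood $U_y$ of $y$.

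By Rokhlin's lemma and regularity of $\nu$, there are finitely many compact sets $K_j$, each contained in some $U_{y_j}$, such that the sets $g^tK_j$, $0\le t<N$, are pairwise disjoint and have total measure greater than $1-\eps$. Choose open sets $W_j\supseteq K_j$ with the same disjointness property. Choose continuous $a_j:\T^k\to[0,1]$, supported in $W_j$ and equal to $1$ on $K_j$. Define
\begin{equation}\label{tower}
H(F^t(y,x))=F^t\big(y,G_t^{y_j,a_j(y)}x\big)\qquad(y\in W_j,\ 0\le t<N),
\end{equation}
and $H=\id$ elsewhere. This is a homeomorphism by item (1).

If $y$ is in the top level of a tower or outside the towers, then $gy$ is in a bottom level or outside the towers, and over such points $H=\id$. Hence \eqref{tower} also holds for $t=N$, and $HF=FH$ outside the towers. Item (2) now shows that $HF$ is $\eps$-close to $FH$. Every $F$-invariant $\mu$ projects to $\nu$. By item (3), the integral of $\varphi\circ H-\bar\varphi$ over $\bigcup_{t,j}g^tK_j\times\T^d$ has modulus at most $\eps$. The complement has measure less than $\eps$. This proves the claim.

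Let $\mathcal C$ be the conjugacy class of $F$ and let $f=H_0FH_0^{-1}\in\mathcal C$. Applying the claim to $\varphi\circ H_0$, we see that $f$ is a limit of elements of $\mathcal C\cap\mathcal V(\varphi,\eps')$ for any $\eps'>0$. Given $O$, apply the claim to a nonzero function $\varphi\ge0$ supported in $H_0^{-1}O$. Then $\int\bar\varphi\,d\nu>0$. So for small $\eps$, every invariant measure of $H_0HFH^{-1}H_0^{-1}$ gives positive mass to $O$, and every forward orbit of this map meets $O$. Lemma \ref{baire} completes the proof.
\end{proof}

\subsection{The Differentiable Case}\label{setup}

Fix $A\in\GL(d,\Z)$ with no hyperbolic factor, and integers $r\geq1$ and $j\ge m(A)$. Choose the roots $\lambda_i$ in Lemma \ref{dense} on the unit circle. They generate a multiplicative group of rank at most $m(A)$. Hence there are $\theta\in\T^j$, with $1,\theta_1,\dots,\theta_j$ rationally independent, and an integer $q_0\geq2$, such that each $\lambda_i$ is a $q_0$-th root of unity times $\exp(2\pi\sqrt{-1}\langle n_i,\theta\rangle)$ for some $n_i\in\Z^j$.

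For a multiple $q$ of $q_0$ put
$$\K=\T^j\times\Z/q\Z,\qquad\vartheta=(\theta,1)\in\K .$$
Then $\lambda_i=\chi_i(\vartheta)$ for a character $\chi_i$ of $\K$. We use an invariant metric on $\K$ that is flat on components and keeps different components at distance at least $1$.

Put
\begin{equation}\label{depth}
\ell=6d+7,\qquad\Lambda=\max\{2,\|A\|,\|A^{-1}\|\},\qquad D=1+2r\ell\log\Lambda .
\end{equation}
Fix a smooth $1$-periodic function $V$ with $V=0$ on $[-\frac14,\frac14]$ and $V=-D$ on $[\frac38,\frac58]$. Let $\PP=\R\cup\{\infty\}$ be the projective line. It is a circle on which dilations and translations act smoothly. On the torus
$$Y=\T\times\T\times\T^d\times\T^j\times\PP$$
consider, for $\alpha\in\T$, the diffeomorphism
$$F_\alpha(w,\sigma,x,\psi,z)=\big(w+\alpha,\ \sigma,\ Ax,\ \psi+\theta,\ \exp(V'(\sigma))\,z\big).$$
Its linear part is $A\oplus I_{j+3}$, after reordering the coordinates. The sign of $V'(\sigma)$ distinguishes the three behaviors mentioned in the introduction.

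Inside a transition block, $\sigma$ will advance by a small step $\eta>0$. The model for this is the following map of $\R\times\T^d\times\K\times\PP$:
$$T_\eta(\sigma,x,\psi,z)=\Big(\sigma+\eta,\ Ax,\ \psi+\vartheta,\ \exp\Big(\frac{V(\sigma+\eta)-V(\sigma)}\eta\Big)z\Big).$$
The next proposition is also proved in the appendix.

\begin{mainproposition}\label{propB}
Fix a multiple $q$ of $q_0$, points $x_0\in\T^d$, $z_0\in\R$, and $0<\delta<\frac1{100}$. For every small $\eta>0$ there is a smooth family $(Q_a)_{a\in[0,1]}$ of diffeomorphisms of $\R\times\T^d\times\K\times\PP$, preserving $\sigma$ and $\psi$, with the following properties.
\begin{description}
\item[(1)] $Q_0=\id$, and $Q_a$ is the identity where $\sigma\le\frac12$ or $\sigma\ge\ell$.
\item[(2)] As $\eta\to0$, the map $(a,p)\mapsto Q_a(p)$ tends to $(a,p)\mapsto p$ in $C^r$.
\item[(3)] $(Q_aT_\eta)^t=T_\eta^t$ at all points with $\sigma\le\frac12$ and $\sigma+t\eta\ge\ell$.
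\item[(4)] There is a nonempty open set $W\subseteq(-\eta,\eta)\times\K$ such that, for $(\sigma,\psi)\in W$ and all $x,z$, the forward $Q_1T_\eta$-orbit of $(\sigma,x,\psi,z)$ meets the set where
$$0<\sigma<\ell,\quad\dist(\sigma,\Z)<\delta,\quad\dist(x,x_0)<\delta,\quad\dist(\psi,0)<\delta,\quad|z-z_0|<\delta .$$
\end{description}
\end{mainproposition}

\begin{mainlemma}\label{lemB}
For every $\alpha\in\T$ and every nonempty open $O\subseteq Y$, the map $F_\alpha$ is a $C^r$ limit of maps in $\mathcal U(O)$, each of which is $C^\infty$ conjugate to some $F_{\alpha'}$.
\end{mainlemma}

\begin{proof}
Fractions $p/q$ in lowest terms with $q_0\mid q$ are dense, so we may assume that $\alpha=p/q$ is one of them. We may also assume that $O$ is a product of open sets whose first factor is an arc $I_0$ of length less than $1/(2q)$.

\medskip\noindent\textbf{Step 1. Making room for a block.}
Fix a smooth $\frac1q$-periodic function $\beta$ on $\T$, with integral $1$, that vanishes near $\overline{I_0}+\frac1q\Z$. Let $I\subseteq I_0$ be a short closed arc. Let $h:\T\to\R$ be any smooth $\frac1q$-periodic function supported in $I+\frac1q\Z$. Define
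\begin{align*}
v(s)&=\int_\T\big(V'(s+h(u))-V'(s)\big)\,du,\\
\Delta(w,s)&=\int_0^w\big(V'(s+h(u))-V'(s)-\beta(u)v(s)\big)\,du .
\end{align*}
Then $\Delta$ is $\frac1q$-periodic in $w$. Moreover $\|v\|_{C^r}\le2q|I|\,\|V\|_{C^{r+1}}$, whatever $h$ is. For $\tau>0$ put
$$H(w,s,x,\psi,z)=\big(w,\ s+h(w),\ x,\ \psi,\ \exp(\Delta(w,s)/\tau)\,z\big),\qquad G=HF_{\alpha+\tau}H^{-1}.$$
With $s=\sigma-h(w)$, a direct computation gives
\begin{gather}
G(w,\sigma,x,\psi,z)=\big(w+\alpha+\tau,\ s+h(w+\tau),\ Ax,\ \psi+\theta,\ \exp(\Xi)\,z\big),\label{G}\\
\Xi=\frac1\tau\int_w^{w+\tau}\big(V'(s+h(u))-\beta(u)v(s)\big)\,du .\notag
\end{gather}
Since $h=0$ on the support of $\beta$, the function $\Xi$ tends to $V'(\sigma)-\beta(w)v(\sigma)$ in $C^\infty$ as $\tau\to0$. Thus $G$ lies in any prescribed $C^r$ neighborhood of $F_\alpha$ if we first take $I$ short, then choose $h$ freely, and then take $\tau$ small. Here we use that the block is rare: the $w$-average of the dilation rate changes only by $v$, and the small term $\beta v$ restores it exactly.

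\medskip\noindent\textbf{Step 2. Moving the target.}
Choose $h$ with $h(I)\supseteq[0,1]$. Then $H^{-1}O$ meets $\{\sigma=0\}$. The conclusion of the lemma for $F_{\alpha+\tau}$ and $H^{-1}O$ shows, after conjugation by $H$, that $G$ is a limit of maps of the required kind. So it suffices to prove the lemma for open sets that meet $\{\sigma=0\}$. Translations of $\psi$ commute with all the maps $F_{\alpha'}$. We may therefore start again, with $\alpha=p/q$ and $I_0$ as above and with
$$O=I_0\times(-\delta,\delta)\times B(x_0,\delta)\times B(0,\delta)\times(z_0-\delta,z_0+\delta),\qquad\delta<\tfrac1{100}.$$

\medskip\noindent\textbf{Step 3. Inserting the block.}
In Step 1 choose $h$ so that it maps a subarc $I'\subseteq I$ affinely onto $[-2,2\ell+6]$, with slope $\kappa>0$. Put $\eta=\kappa\tau$ and
$$S_1=(-\tfrac13,\tfrac13),\quad S_2=(\tfrac16,\tfrac56),\qquad o_1=0,\quad o_2=\ell+4 .$$
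For $l=1,2$ let $Y_l$ be the open set of points of $Y$ with
$$w=w'+b\alpha,\qquad\sigma=s+h(w')\bmod1,\qquad\tilde\sigma:=s+h(w')-o_l\in(-1,\ell+1),$$
where $w'\in I'$, $b\in\Z/q\Z$ and $s\in S_l$. We have $-\frac43<h(w')<\ell+\frac43$ on $Y_1$ and $\ell+2<h(w')<2\ell+5$ on $Y_2$. So the two sets have disjoint closures. The coordinates $(s;\tilde\sigma,x,(\psi,b),z)$ identify $Y_l$ with
$$S_l\times(-1,\ell+1)\times\T^d\times\K\times\PP ,$$
and they do not depend on $\tau$. Since $\beta=0$ on $I+\frac1q\Z$, formula \eqref{G} says that $G=\id\times T_\eta$ in these coordinates. For small $\tau$, orbits enter $Y_l$ only at points with $\tilde\sigma\le-1+\eta$, and leave only from points with $\tilde\sigma\ge\ell+1-\eta$.

Choose smooth compactly supported $a_l:S_l\to[0,1]$ with $a_1=1$ on $[-\frac14,\frac14]$ and $a_2=1$ on $[\frac14,\frac34]$. Let $Q$ act on $Y_l$ by fixing $s$ and applying the map $Q_{a_l(s)}$ of Proposition \ref{propB}. Let $Q=\id$ elsewhere. By items (1) and (2), $Q$ is a smooth diffeomorphism that tends to the identity in $C^r$ as $\tau\to0$. Thus $f=QG$ lies in the prescribed neighborhood of $F_\alpha$ for small $\tau$. We also require that $1,\alpha+\tau,\theta_1,\dots,\theta_j$ be rationally independent.

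\medskip\noindent\textbf{Step 4. The map $f$ is conjugate to $F_{\alpha+\tau}$.}
On $Y_l$ define $P=f^tG^{-t}$, where $t\ge0$ is any integer with $\tilde\sigma-t\eta\in(-1,\frac12)$. By item (1) this does not depend on $t$, so $P$ is a smooth diffeomorphism of $Y_l$. By items (1) and (3) it is the identity where $\tilde\sigma<\frac12$, where $\tilde\sigma>\ell$, and where $a_l(s)=0$. Extend it by the identity to $Y$. The relation $PG=fP$ holds by definition at points that lie in $Y_l$ together with their $G$-images. At all other points both sides equal $G$. Hence $f=(PH)F_{\alpha+\tau}(PH)^{-1}$.

\medskip\noindent\textbf{Step 5. Every orbit meets $O$.}
The map $f$ preserves $s=\sigma-h(w)\in\T$ and acts on $(w,\psi)$ by a minimal rotation. Given a point of $Y$, choose $l$ and a representative of $s$ with $a_l(s)=1$. For this $s$, the condition $(\tilde\sigma,(\psi,b))\in W$ defines a nonempty open set of pairs $(w,\psi)$. The forward orbit enters this set. By item (4) it then reaches a point of $Y_l$ with $b=0$, hence $w\in I_0$, whose other coordinates satisfy the inequalities defining $O$. So $f\in\mathcal U(O)$.
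\end{proof}

\section{Proof of Main Theorems}\label{sec4}

\subsection{Proof of Theorem \ref{thmA}}

Nearby maps are homotopic, so (II) implies (I).

Assume (I), and let $f$ be minimal with linear part $L$. Since $f$ has no fixed point, its Lefschetz number $\det(I_n-L)$ is zero. Suppose that an irreducible factor $p$ of the characteristic polynomial has no root of modulus one. The integer row vectors $u$ with $u\,p(L)=0$ form a nonzero lattice invariant under $L^{\pm1}$. A basis of this lattice defines a surjective homomorphism $\pi:\T^n\to\T^k$ with $\pi L=B\pi$, where $B\in\GL(k,\Z)$ and $p(B)=0$. Take $h$ from Lemma \ref{franks}. Then $h^{-1}(0)$ is a nonempty proper closed invariant set, a contradiction. This proves (III).

Assume (III). Some nonzero rational linear form is fixed by $L$. So there is a flag of $L$-invariant subspaces
$$\Q^n=W_0\supset W_1\supset\dots\supset W_k=0$$
such that $W_0/W_1$ is one-dimensional with trivial action, and $L$ has irreducible characteristic polynomial on each $W_i/W_{i+1}$. In a basis of $\Z^n$ adapted to the lattices $W_i\cap\Z^n$, the matrix $L$ is block lower triangular. Its first diagonal block is $(1)$, and every diagonal block satisfies the hypothesis of Proposition \ref{propA}.

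Let $L_i$ be the automorphism given by the first $i$ blocks of rows and columns. Then $L_1$ is a limit of irrational rotations. Write $L_{i+1}(y,x)=(L_iy,Ax+By)$. If $g$ is strictly ergodic and close to $L_i$, then $(y,x)\mapsto(gy,Ax+By)$ is close to $L_{i+1}$. By Lemma \ref{lemA} it is a limit of strictly ergodic homeomorphisms. Induction on $i$ gives (II). \qed

\subsection{Proof of Theorem \ref{thmB}}

Take $j=k-3$ in Section \ref{setup}. Let $\mathcal C\subseteq\Diff^r(Y)$ consist of the maps that are homotopic to $F_0$ and $C^\infty$ conjugate to some $F_\alpha$. Let $f=H_0F_\alpha H_0^{-1}\in\mathcal C$ and let $O\neq\emptyset$ be open. Apply Lemma \ref{lemB} to $H_0^{-1}O$ and conjugate by $H_0$. This shows that $f$ is a limit of elements of $\mathcal C\cap\mathcal U(O)$. By Lemma \ref{baire}, $\overline{\mathcal C}$ contains a minimal $C^r$ diffeomorphism. It is homotopic to $F_0$, so its linear part is $A\oplus I_k$. \qed

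\subsection{Proof of Corollary \ref{corA} and Corollary \ref{corB}}

Corollary \ref{corA} follows from Theorem \ref{thmB} and the implication (I)$\Rightarrow$(III) of Theorem \ref{thmA}. For Corollary \ref{corB}, let $A$ be the companion matrix of the minimal polynomial of $\lambda$. It lies in $\GL(d,\Z)$, has no hyperbolic factor, and satisfies $m(A)=1$. Apply the two theorems to $A\oplus I_{n-d}$. \qed

\section{Appendix: Proof of Propositions \ref{propA} and \ref{propB}}

\subsection{Notions and Notations}

Let $n,J\ge2$ be integers and let $\mathbf 1=(1,\dots,1)\in\R^d$. For $0\le i<J$, the \emph{$i$-th grid} divides $\T^d$ into cubes of side $1/n$ with vertices in $\frac1n(\Z^d+\frac iJ\mathbf 1)$. Its \emph{core} $C_i$ is the compact set of points $x$ such that every coordinate of $nx-\frac iJ\mathbf 1$ is at distance at least $\frac1{3J}$ from $\Z$.

\subsection{Basic Lemmas}

\begin{Lem}\label{grid}
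{\bf(1)} Each $x\in\T^d$ lies outside at most $d$ of the cores $C_i$.

{\bf(2)} Assign a number in $[0,R]$ to each cube of the $i$-th grid. Then there is a smooth $c:\T^d\to[0,R]$ that takes the assigned value on the part of $C_i$ in each cube, with $\|c\|_{C^r}\le CRn^r$. The constant $C$ depends only on $d,J,r$.
\end{Lem}

\begin{proof}
Each coordinate of $x$ excludes at most one index $i$, which gives (1). For (2), put in each cube a multiple of a rescaled copy of one fixed bump function.
\end{proof}

The next lemma produces a central displacement of fixed size by small pushes, even when $A$ has Jordan blocks. We use the notation of Section \ref{setup} and the vector $e$ of Lemma \ref{dense}.

\begin{Lem}\label{push}
There are smooth maps $u_\eta:\R\times\K\to\R^d$, vanishing for $|\sigma|\ge\frac1{10}$, and a constant $C$ such that for all small $\eta>0$:
\begin{description}
\item[(1)] the map $u_\eta(\sigma,\psi)-Au_\eta(\sigma-\eta,\psi-\vartheta)$ has $C^r$ norm at most $C\eta$;
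\item[(2)] $|u_\eta(\omega\eta,\psi)-e|\le C(|\omega|+\dist(\psi,0))$ for $|\omega|\le1$.
\end{description}
\end{Lem}

\begin{proof}
Write $e=\re\sum_ie_i$ with $e_i\in E_i$. Write $A|_{E_i}=\lambda_i\exp N_i$ with $N_i^d=0$. Let $U$ be a smooth function supported in $(-\frac1{10},\frac1{10})$ and equal to $\sigma^d/d!$ near $0$. Put
$$v_i(\sigma)=\sum_{k=0}^d\eta^{-k}U^{(d-k)}(\sigma)N_i^ke_i,\qquad u_\eta(\sigma,\psi)=\re\sum_i\chi_i(\psi)v_i(\sigma).$$
On a fixed neighborhood of $0$ we have $v_i(\sigma)=\exp(\sigma N_i/\eta)e_i$, which gives (2). Also $\eta v_i'-N_iv_i=\eta U^{(d+1)}e_i$. Differentiating $\exp(tN_i)v_i(\sigma-t\eta)$ in $t$, we obtain
$$v_i(\sigma)-\exp(N_i)v_i(\sigma-\eta)=\eta\int_0^1U^{(d+1)}(\sigma-t\eta)\exp(tN_i)e_i\,dt .$$
Since $\lambda_i\chi_i(\psi-\vartheta)=\chi_i(\psi)$, this gives (1).
\end{proof}

\subsection{Proof of Proposition \ref{propA}}

Subtracting means and rescaling, we may assume that all $\varphi\in\mathcal F$ have zero mean and satisfy $\|\varphi\|\le1$. We may take $\eps<1/2$. It is enough to prove the estimates up to constant factors independent of $\eps$.

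Suppose $d\ge2$. A root of modulus one is then simple and not real. So Lemma \ref{dense} gives a plane $E$, and we choose a Euclidean norm on $\R^d$ for which $A|_E$ is an isometry. Let $E_R$ be the open disc of radius $R$ about $0$ in $E$. By Lemma \ref{dense}, the mean of a nontrivial character over $x+E_R$ tends to zero as $R\to\infty$, uniformly in $x$. By compactness of $\mathcal F$ we can fix $R\geq1$ so that
\begin{equation}\label{disc}
\text{the mean of $\varphi$ over $x+E_R$ has modulus less than $\eps$}\quad(\varphi\in\mathcal F,\ x\in\T^d).
\end{equation}
If $d=1$, put $R=1$. Choose integers $n_0\ge R/\eps$, $n_1\ge n_0/\eps$ and $J\ge d/\eps$, and let $N=Jn_1$.

Given $\varphi_0,\dots,\varphi_{N-1}$, define for $0\le i<J$
$$\Phi_i(x)=\frac1{n_1}\sum_{t=in_1}^{(i+1)n_1-1}\varphi_t(A^tx),\qquad U_i=\{x:|\Phi_i(x)|<\eps\}.$$
We shall find compact sets $C_i$, with each point outside at most $d$ of them, and isotopies $(\Gamma^i_s)_{s\in[0,2]}$ such that $\Gamma^i_0=\id$ and
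\begin{equation}\label{iso}
\Gamma_2^i(C_i)\subseteq U_i,\qquad\dist(A^t\Gamma^i_sx,A^t\Gamma^i_{s'}x)\le\eps+R|s-s'|\quad(0\le t\le N).
\end{equation}

If $d=1$, then $A=\pm1$, and $U_i\ne\emptyset$ because $\Phi_i$ has zero mean. Let the $C_i$ be the complements of disjoint open arcs. Take an orientation preserving circle homeomorphism that maps $C_i$ into $U_i$. It has a lift that moves points by at most $2$. Linear interpolation between this lift and the identity gives $\Gamma^i_s$.

Let $d\geq2$. Choose $n$ so large that the image of a cube of side $1/n$ under each $A^t$, $0\le t\le N$, has diameter less than $\eps$. Let $C_i$ be the cores of the $J$ grids. Since $AE_R=E_R$, estimate \eqref{disc} also holds for $\Phi_i$. As $E_R$ is connected, the open set $\{c\in E_R:x+c\in U_i\}$ is nonempty for every $x$.

For each center $p$ of a cube of the $i$-th grid, choose $c_p\in E_R$ with $p+c_p\in U_i$. If $p\neq p'$ and $p+sc_p=p'+sc_{p'}$ in $\T^d$ for some $s$, then $c_p-c_{p'}$ lies on one of countably many lines that depend only on $p,p'$. Since $\dim E=2$, we can choose the $c_p$ so that no such collision occurs. Let $\beta:\T^d\to[0,1]$ be smooth, with $\beta(0)=1$ and with support so small that the terms of
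$$\sum_p\beta(x-p-sc_p)\,c_p$$
have disjoint supports for each $s\in[0,1]$. The flow $\Psi_s$ of this time-dependent vector field moves points along $E$ with speed at most $R$, and $\Psi_1(p)=p+c_p\in U_i$.

Thus $\Psi_1^{-1}U_i$ is a neighborhood of all the centers. Radial compression in each cube gives an isotopy $(\Theta_s)_{s\in[0,1]}$ that starts at the identity, preserves every cube, and satisfies $\Theta_1(C_i)\subseteq\Psi_1^{-1}U_i$. Put $\Gamma_s^i=\Theta_s$ for $s\le1$ and $\Gamma^i_s=\Psi_{s-1}\Theta_1$ for $s\ge1$. Then \eqref{iso} holds. The first half contributes at most $\eps$ by the choice of $n$, and the second at most $R|s-s'|$ because $A|_E$ is an isometry.

Finally, for $t=in_1+k$ with $0\le k\le n_1$, put
$$G^a_t=\Gamma^i_{as(k)},\qquad s(k)=2\min\Big\{1,\frac k{n_0},\frac{n_1-k}{n_0}\Big\}.$$
Item (1) is clear. By \eqref{iso}, the distance in item (2) is at most $\eps+2R/n_0\le3\eps$. If $x\in C_i$, the average of $\varphi_t(A^tG^1_tx)$ over the $i$-th block differs from $\Phi_i(\Gamma_2^ix)$ by at most $4n_0/n_1$. So it has modulus less than $5\eps$. The remaining blocks form a proportion at most $d/J\le\eps$. Hence the expression in item (3) is less than $6\eps$. \qed

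\subsection{Proof of Proposition \ref{propB}}

\noindent\textbf{Step 1. Choices independent of $\eta$.}
Choose $R>0$ so that $\{te:0\le t\le R\}$ is $\frac\delta4$-dense in $\T^d$. Choose a smooth $\gamma:\PP\to\R$ with
$$\gamma(z)=\frac{2R}\delta(z-z_0)\quad\text{for }|z-z_0|\le\delta .$$
Let $0<\eps<\delta/2$ be a small number, to be specified in Step 6 in terms of $R$, $\delta$ and the constant of Lemma \ref{push}. Cover $\PP$ by two proper closed arcs $Z_1,Z_2$. Choose smooth isotopies $(g_a^l)_{a\in[0,1]}$ of $\PP$ with $g_0^l=\id$ and $g^l_1(Z_l)\subseteq(z_0-\eps,z_0+\eps)$.

Let $\rho:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-\frac1{10}]$ and to $1$ on $[\frac1{10},\infty)$. Let $\beta_0$ be smooth, supported in $(-\frac12,\frac12)$ and equal to $1$ on $[-\frac14,\frac14]$.

The block consists of $2d+2$ \emph{attempts}, indexed by pairs $(i,l)$ with $0\le i\le d$ and $l=1,2$. Assign to them distinct integers $b\in\{1,4,\dots,6d+4\}$. An attempt will act only where $b-\frac14<\sigma<b+\frac94$. These intervals are disjoint and lie in $(\frac12,\ell)$.

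\medskip\noindent\textbf{Step 2. Times and displacements.}
For each attempt choose integers $t_-,t_*,t_+$ with
\begin{gather*}
|t_-\eta-(b+\tfrac12)|\le\eta,\qquad|t_+\eta-(b+\tfrac32)|\le\eta,\\
|t_*\eta-(b+1)|<\tfrac\delta2,\qquad\dist(t_*\vartheta,0)<\eps .
\end{gather*}
This is possible for small $\eta$, because the return times of a compact group rotation have bounded gaps.

Use the grids with $J=d+1$ and $n=\lceil4\sqrt d\,\delta^{-1}\Lambda^{\ell/\eta}\rceil$. By Lemma \ref{grid}(1) their cores cover $\T^d$. The image of a cube under $A^{t_*}$ has diameter at most $\delta/4$. By the choice of $R$ and Lemma \ref{grid}(2), there is for the attempt $(i,l)$ a smooth function $c:\T^d\to[0,R]$ with
\begin{equation}\label{aim}
\dist\big(A^{t_*}\xi+c(\xi)e,\ x_0\big)\le\tfrac\delta2\quad(\xi\in C_i),\qquad\|c\|_{C^r}=O(\Lambda^{r\ell/\eta}).
\end{equation}

\medskip\noindent\textbf{Step 3. Definition of $Q_a$.}
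Put
$$k_\pm(\sigma,x)=\frac{\delta}{2R}\exp(-D/\eta)\,\beta_0\Big(\frac\sigma\eta-t_\pm\Big)\,c(A^{-t_\pm}x).$$
Each attempt consists of the following five maps. Coordinates that are not displayed stay fixed.
\begin{description}
\item[(a)] $z\mapsto g^l_{a\rho(\sigma-b)}\circ\big(g^l_{a\rho(\sigma-b-\eta)}\big)^{-1}(z)$;
\item[(b)] $z\mapsto z+a\,k_-(\sigma,x)$;
\item[(c)] $x\mapsto x+a\gamma(z)\big(u_\eta(\sigma-t_*\eta,\psi)-Au_\eta(\sigma-t_*\eta-\eta,\psi-\vartheta)\big)$;
\item[(d)] $z\mapsto z-a\,k_+(\sigma,x)$;
\item[(e)] the map (a) with $\rho$ replaced by $1-\rho$ and $b$ by $b+2$.
\end{description}
Each is a smooth diffeomorphism. For small $\eta$, the maps (a), (c) and (e) are supported where $\sigma$ is within $\frac15$ of $b$, $b+1$ and $b+2$ respectively. There $V(\sigma)=V(\sigma-\eta)=0$. The maps (b) and (d) are supported where $\sigma$ is within $2\eta$ of $b+\frac12$ and $b+\frac32$. There $V(\sigma)=-D$. All these supports, over all attempts, are disjoint. Let $Q_a$ be the composition of all the maps. Item (1) holds.

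\medskip\noindent\textbf{Step 4. Proof of item (2).}
The maps (a) and (e) differ from the identity by $O(\eta)$ in $C^r$, jointly with the parameter $a$. So does (c), by Lemma \ref{push}(1). Since $0\le t_\pm\le\ell/\eta$, formulas \eqref{aim} and \eqref{depth} give
$$\|k_\pm\|_{C^r}=O\big(\eta^{-r}\exp(-D/\eta)\,\Lambda^{2r\ell/\eta}\big)=O\big(\eta^{-r}\exp(-1/\eta)\big)\to0 .$$
Translations form a smooth flow on $\PP$, so (b) and (d) also tend to the identity in $C^r$.

\medskip\noindent\textbf{Step 5. Proof of item (3).}
Write $\sigma=(t+\omega)\eta$ with $t\in\Z$ and $-\frac12\le\omega<\frac12$. The map $T_\eta$ increases $t$ by one and preserves
$$\omega,\qquad\xi=A^{-t}x,\qquad\zeta=\exp(-V(\sigma)/\eta)\,z .$$
Follow a $Q_aT_\eta$-orbit that arrives at the attempt $(i,l)$ with values $\xi_0,\zeta_0$.

The successive maps (a) telescope and change $\zeta_0$ to $g^l_a(\zeta_0)$. The map (b) acts only when $t=t_-$, and changes $\zeta$ to
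\begin{equation}\label{reg}
\zeta_1=g_a^l(\zeta_0)+\frac{a\delta}{2R}\beta_0(\omega)c(\xi_0).
\end{equation}
While $|\sigma-b-1|\le\frac14$ we have $z=\zeta_1$. Induction on $t$ shows that in this range
\begin{equation}\label{pos}
x=A^t\xi_0+a\gamma(\zeta_1)\,u_\eta(\sigma-t_*\eta,\psi).
\end{equation}
At the end of the range the last term vanishes, so $\xi$ is again $\xi_0$. The map (d) acts only when $t=t_+$, and subtracts from $\zeta$ exactly what (b) added. Finally the maps (e) telescope to $(g_a^l)^{-1}$.

Thus the orbit leaves the attempt with the same $\omega,\xi,\zeta$ as it had on arrival. This proves item (3).

\medskip\noindent\textbf{Step 6. Proof of item (4).}
Let $W=\{(\sigma,\psi):|\sigma|<\eps\eta,\ \dist(\psi,0)<\eps\}$ and take $a=1$. An orbit starting over $W$ has initially $t=0$ and $|\omega|<\eps$. By Step 5 it arrives at every attempt with its initial values $\xi_0,\zeta_0$. Choose $(i,l)$ with $\xi_0\in C_i$ and $\zeta_0\in Z_l$, and look at the time $t=t_*$ of this attempt.

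At that time $|\sigma-b-1|<\delta$ and $\dist(\psi,0)<2\eps<\delta$. By \eqref{reg},
$$\Big|z-z_0-\frac\delta{2R}c(\xi_0)\Big|<\eps .$$
Hence $|z-z_0|<\delta$ and $|\gamma(z)-c(\xi_0)|<2R\eps/\delta$. Lemma \ref{push}(2) gives $|u_\eta(\omega\eta,\psi)-e|\le3C\eps$. Since $|\gamma(z)|\le2R$, formulas \eqref{pos} and \eqref{aim} yield
$$\dist(x,x_0)\le\frac\delta2+\frac{2R|e|}\delta\,\eps+6RC\eps .$$
We choose $\eps$ in Step 1 so that this is less than $\delta$. This proves item (4) and the proposition. \qed

\end{document}
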